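\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\renewcommand{\L}{\mathbb L}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Xc}{\mathcal X}
\newcommand{\dd}{\mathrm d}
\newcommand{\TV}{\mathrm{TV}}
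\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\1}{\mathbf 1}
\newcommand{\fhat}{\widehat f}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Interactive local privacy and Gaussian white noise]{Interactive local differential privacy: Asymptotic equivalence with Gaussian white noise without a smoothness threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that density estimation under local differential privacy is asymptotically equivalent, in the sense of Le Cam, to a Gaussian white noise inverse problem in which the statistician chooses the operators.
The result covers all sequentially interactive mechanisms, even those with as many rounds as data holders, and the sample size is the same on both sides.
Without privacy, such an equivalence requires smoothness above $1/2$ and a lower bound on the density.
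Under privacy neither is needed: in every dimension, equivalence holds over each Besov ball $\Bc^s_{pq}$ with $s>d(1/p-1/2)_+$, hence for every $s>0$ if $p\geq2$.
It follows from a non-asymptotic, dimension-free bound on the Le Cam distance.
For small privacy parameter the Gaussian model can be taken linear, and one-bit randomised response is asymptotically as informative as any other mechanism.
The main tool is an on-line simulation of one adaptive Gaussian design by another, which is analysed through the joint convexity of matrix relative entropy.
\end{abstract}
\maketitle

\section{Introduction}

\subsection*{Problem statement}

Each of $n$ data holders observes an independent random variable $X_i$ with density $f$ and publishes a randomised version $Z_i$ of it.
What can be learnt about $f$ from the published data has so far been worked out one problem at a time, with separate arguments for each loss, function class and type of inference.

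Butucea, Dubois, Kroll and Saumard \cite{BDKS} determined, up to logarithms, the rates of estimation over Besov balls.
They noticed that these rates, including their elbow, are those of a Gaussian inverse problem with degree of ill-posedness $1/2$.
They proposed to regard local privacy as an inverse problem whose operator is chosen by the statistician.
We show that this description is exact at the level of statistical experiments, and that it remains so when every operator is chosen in the light of all earlier releases.

\subsection*{Locally private experiments}

Let $(\Xc,\nu)$ be a standard Borel probability space.
Densities are taken with respect to $\nu$ and belong to $\L^2(\nu)$.

\begin{definition}
An \emph{$\alpha$-private channel} is a measurable function $q(z\mid x)>0$ on $[0,1]\times\Xc$ with $\int_0^1q(z\mid x)\,\dd z=1$ and $q(z\mid x)\leq e^\alpha q(z\mid x')$ for all $z,x,x'$.
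We identify it with the operator
\[ Kf(z)=\int q(z\mid x)f(x)\,\nu(\dd x). \]
\end{definition}

Every standard Borel probability space is an image of Lebesgue measure on $[0,1]$, so the choice of output space is no restriction.
We put
\[ a=e^\alpha-1,\qquad \tau=\tanh(\alpha/2). \]
The simplest channel is \emph{randomised response} to a function $\varphi$ with $|\varphi|\leq1$.
It returns $\pm1$ with probability $(1\pm\tau\varphi(x))/2$.

Let $\Kc$ be a set of $\alpha$-private channels.
We compare three \emph{models}, each described by its queries and the answers that they receive.
\begin{itemize}
\item In the \emph{private model} $\Pc$, a query is a channel $K\in\Kc$, and the answer is a random variable $Z$ with density $Kf$.
\item In the \emph{white noise model} $\Gc$, a query is a channel $K\in\Kc$, and the answer is the process
\[ \dd Y(z)=2\sqrt{Kf(z)}\,\dd z+\dd W(z),\qquad z\in[0,1], \]
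where $W$ is a Brownian motion.
\item In the \emph{linear model} $\Lc_\sigma$, a query is a function $\varphi$ with $|\varphi|\leq1$, and the answer is $\sigma\int\varphi f\,\dd\nu+\xi$, where $\xi$ is standard normal.
\end{itemize}
A \emph{protocol} with $n$ steps draws a random seed and then puts $n$ queries.
Each query is a measurable function of the seed and the earlier answers, and each answer uses fresh randomness.
The seed and the answers form the \emph{transcript}.
When $\Kc$ contains all $\alpha$-private channels, the protocols in $\Pc$ are the sequentially interactive mechanisms of \cite{DJW,BDKS}, with public randomness allowed.

\subsection*{Asymptotic equivalence without privacy}

Nussbaum \cite{Nus} proved that a sample of size $n$ from a density $f$ on $[0,1]$ is asymptotically equivalent to observing
$\dd Y=2\sqrt f\,\dd z+n^{-1/2}\dd W$.
His densities have H\"older smoothness $s>1/2$ and are bounded away from zero.
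Equivalence fails for $s=1/2$ \cite{BZ}, and it fails when the densities may be too small \cite{RSH}.

This theorem cannot be carried over by privatising both sides, since an equivalence between raw data experiments need not survive privatisation; see \cite{IR}.
Moreover, under interaction the $Z_i$ are dependent and each may come from a channel that is never used again.
There are then no blocks of similar observations to which a central limit theorem could be applied.

\subsection*{Le Cam distance under privacy constraints}

Fix a class $\Fc$ of densities, and let $P^\Pi_f$ be the law of the transcript of a protocol $\Pi$.
For two models $\Mc$ and $\Mc'$ define
\[ \delta_n(\Mc,\Mc')=\sup_{\Pi'}\,\inf_{\Pi,T}\,\sup_{f\in\Fc}\TV\big(TP_f^{\Pi},P_f^{\Pi'}\big). \]
Here $\Pi$ and $\Pi'$ are protocols with $n$ steps in $\Mc$ and $\Mc'$, and $T$ is a Markov kernel.
Thus $\delta_n(\Mc,\Mc')$ is small if $\Mc$ can simulate every protocol of $\Mc'$.
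It satisfies the triangle inequality.
We put
\[ \Delta_n(\Mc,\Mc')=\delta_n(\Mc,\Mc')\vee\delta_n(\Mc',\Mc). \]
For any decision problem with loss in $[0,1]$, every risk function attainable in one model is attainable in the other up to any error larger than $\Delta_n$, uniformly over $\Fc$.

\subsection*{Related work}

Minimax theory under local privacy was developed in \cite{DJW} and, for linear functionals, in \cite{RS}.
Recent work on densities treats the cost of adaptation \cite{CCV}, adaptive confidence sets \cite{KR} and weak losses \cite{LCH}.
Interaction improves the rates for testing \cite{BB} and for quadratic functionals \cite{BRS}, so a general description of private experiments has to include it.

The closest earlier result is due to Steinberger \cite{Ste}, who proved local asymptotic mixed normality along subsequences for sequentially interactive mechanisms in regular parametric models.
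Gaussian limits of adaptive experiments with finitely many arms are obtained in \cite{HP,Adu}.
These results concern parameters at distance of order $n^{-1/2}$ from a fixed point.
Vuursteen \cite{Vuu} uses Le Cam's distance in a distributed setting where each server holds a large sample.
Meister \cite{Mei} proved the equivalence of functional linear regression, with independent covariates, and a white noise inverse problem.
In learning theory, local privacy is equivalent to statistical queries up to polynomial factors \cite{KLNRS}, and messages can be shortened to one bit at the price of a constant factor \cite{BS}.
We know of no earlier global asymptotic equivalence for interactive private experiments.

Three ideas in our proofs have precedents.
Lemma~\ref{LEM:EMB} is a discrete variant of Eldan's martingale embedding \cite{Eld}.
The noisy side information in the proof of Lemma~\ref{LEM:PRED} is used as in \cite{EM}.
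In dimension one, Lemma~\ref{LEM:CONTROL} is akin to the logarithmic regret bound for on-line knapsack problems \cite{Lue}.

\subsection*{Main results}

Let $\Fc$ consist of the densities on $[0,1]^d$ in a Besov ball $\Bc^s_{pq}(L)$ with $s>d(1/p-1/2)_+$, and let $\Kc$ contain all $\alpha$-private channels.
In Section~\ref{SEC:WN} we show that, for some $c>0$,
\[ \Delta_n(\Pc,\Gc)=O(n^{-c})\qquad\text{uniformly in }0<\alpha\leq c\log n. \]
This includes the classes with $d=1$ and $s>1/p$ studied in \cite{BDKS}.
It follows from a bound that holds on any sample space and for any $\Kc$, and that only asks for a pilot estimator of very modest accuracy.

In Section~\ref{SEC:LIN} we show that $\Pc$ lies between the linear models $\Lc_\tau$ and $\Lc_{a/2}$.
Both amplitudes equal $\alpha/2+O(\alpha^2)$.
Section~\ref{SEC:EXCH} states the simulation result for Gaussian designs that allows us to handle interaction.

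\subsection*{Notational conventions}

We assume $n\geq3$.
Outside the two corollaries and their proofs, $A\lesssim B$ means $A\leq CB$ with a universal constant $C$.
We write $\|\cdot\|$ for the norm of $\L^2(\nu)$, $|\cdot|$ for other Hilbert norms, and $\preceq$ for the order of symmetric matrices.

A \emph{design} is a linear map $V$ from a Euclidean space into a separable Hilbert space.
An \emph{observation of $u$ with design $V$} is $Vu$ plus standard Gaussian white noise.
By sufficiency, designs with the same \emph{information} $V^*V$ yield observations that can be transformed into each other without knowledge of $u$.
The Kullback--Leibler (KL) divergence between white noise observations with means $v$ and $v'$ is $|v-v'|^2/2$.

\section{Equivalence with Gaussian white noise}\label{SEC:WN}

\begin{definition}
Let $0\leq m<n$.
The class $\Fc$ is \emph{$(m,\rho,\beta)$-localisable} in a model if some protocol with $m$ steps yields an estimator $\fhat_0$ with
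$\sup_{f\in\Fc}\P_f(\|\fhat_0-f\|>\rho)\leq\beta$.
\end{definition}

The case $m=\beta=0$ is that of a class contained in a ball of radius $\rho$.
Given $(m,\rho,\beta)$, we put
\begin{equation}\label{EQ:EPS}
b=a\rho+\frac1n,\qquad \varepsilon_n=\beta+b\log^3n+\Big(\frac{m\,b\log n}{\sqrt n}\Big)^{1/2}.
\end{equation}

\begin{theorem}\label{THM:MAIN}
Let $\alpha>0$ and let $\Kc$ be any set of $\alpha$-private channels.
Let $\Fc$ be totally bounded in $\L^2(\nu)$ and $(m,\rho,\beta)$-localisable in $\Pc$ and in $\Gc$.
Then
\[ \Delta_n(\Pc,\Gc)\lesssim\varepsilon_n. \]
\end{theorem}

The proof is given in Appendix~\ref{APP:WN}.
For fixed $\alpha$, equivalence thus holds as soon as $\sqrt n$ answers determine $f$ up to an error $o(\log^{-3}n)$ with probability tending to one.
If $\alpha=o(\log^{-3}n)$, no pilot estimator is needed, and the bound depends on $\Fc$ only through its diameter.

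Apart from $m$ pilot steps, the simulating protocol puts the very queries that the simulated protocol asks for.
If $\Kc=\{K\}$, then $\Delta_n(\Pc,\Gc)$ is the ordinary Le Cam distance between a non-interactive release and the inverse problem
$\dd Y=2\sqrt{Kf}\,\dd z+n^{-1/2}\dd W$.

\begin{corollary}\label{COR:BESOV}
Let $\Fc$ be the set of Lebesgue densities on $[0,1]^d$ in $\Bc^s_{pq}(L)$, where $1\leq p,q\leq\infty$ and $s>d(1/p-1/2)_+$.
Let $\Kc$ contain the randomised response channels.
There is $c=c(s,p,d)>0$ such that $\Delta_n(\Pc,\Gc)=O(n^{-c})$ uniformly in $0<\alpha\leq c\log n$.
\end{corollary}

Consequently, for all bounded losses, the minimax risks in $\Pc$ and $\Gc$ have the same limits.
The simulation does not depend on the loss and is uniform over $\Fc$.
It therefore also transfers adaptive estimators, tests and honest confidence sets, with their exact constants.

\begin{remark}
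For $m=0$, the linear dependence on $b$ in Theorem~\ref{THM:MAIN} cannot be improved.
Let $\alpha\leq1$, let $\varphi$ take the values $\pm1$ with $\int\varphi\,\dd\nu=0$, and let $\Fc=\{1,1+\rho\varphi\}$.
Let $\Kc$ consist of the channel that applies randomised response to $\varphi$ with probability $1/n$ and otherwise returns a blank.
The total variation distance between the two hypotheses is $\frac{\tau\rho}2\sqrt{2/\pi}+O(\tau^2\rho^2)$ in $\Gc$.
In $\Pc$ it is $\frac{\tau\rho}2\E|R|+O(\tau^2\rho^2)$, where $R$ is a sum of $N\sim\mathrm{Bin}(n,1/n)$ random signs.
For large $n$ we have $\E|R|\leq\E\sqrt N<0.78<\sqrt{2/\pi}$.
Hence $\Delta_n\gtrsim a\rho$ when $a\rho$ is small.
In particular, some form of localisation is necessary.
\end{remark}

\section{Linear Gaussian models}\label{SEC:LIN}

For small $\alpha$, both the square root and the channels can be removed from the Gaussian model.

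\begin{theorem}\label{THM:LIN}
Let $\alpha\leq1$ and let $\Kc$ contain the randomised response channels.
Let $\Fc$ be totally bounded in $\L^2(\nu)$ and $(m,\rho,\beta)$-localisable in $\Pc$, $\Gc$, $\Lc_\tau$ and $\Lc_{a/2}$.
Then
\[ \delta_n(\Pc,\Lc_\tau)+\delta_n(\Lc_{a/2},\Pc)\lesssim\varepsilon_n
\quad\text{and}\quad
\Delta_n(\Pc,\Lc_\tau)\lesssim\varepsilon_n+\alpha\,(\sqrt n\,b\log n)^{1/2}. \]
\end{theorem}

\begin{corollary}\label{COR:LIN}
Let $\Fc$ be as in Corollary~\ref{COR:BESOV}.
The following statements hold with an error $O(n^{-c})$ for some $c>0$, uniformly in $\alpha$.
\begin{enumerate}
\item If $\alpha\leq1/2$, every sequentially interactive $\alpha$-private protocol can be simulated by $n$ randomised responses at the level $\alpha'=\alpha+O(\alpha^2)$ defined by $\tanh(\alpha'/2)=a/2$.
\item If $\alpha\leq n^{-1/6}$, the model of all sequentially interactive $\alpha$-private protocols is equivalent to $\Lc_\tau$.
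\end{enumerate}
\end{corollary}

The proofs are given in Appendix~\ref{APP:LIN}.

\section{Exchanging adaptive Gaussian designs}\label{SEC:EXCH}

We shall see that a private answer is close to a short sequence of Gaussian observations with random designs, whose expected information is that of the white noise answer.
The actual information differs from the expected one by a matrix of order one at every step.
Since the next query depends on the present answer, these fluctuations cannot be averaged out afterwards.
The following result shows that they can be absorbed on-line.

Let $h$ be a random vector in a Euclidean space with $|h|\leq b$.
Consider a \emph{run} of successive observations
\[ O_1,O_1',Y_1,\ \ldots,\ O_n,O_n',Y_n,\ O_{n+1}. \]
The variables $O_t$ and $O_t'$ are drawn from arbitrary Markov kernels, given $h$ and the earlier observations.
The variable $Y_t$ is an observation of $h$ with a design $V_t$ that is determined by the run up to $O_t'$.

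\begin{proposition}\label{PROP:EXCH}
Let $U_t$ be another design determined by the run up to $O'_t$, and let $\|U_t\|_\HS,\|V_t\|_\HS\leq1$.
Suppose that, for each $t$, one of $U_t^*U_t$ and $V_t^*V_t$ is the conditional expectation of the other, given the run up to $O_t$.
Then there is a randomised \emph{device} with the following property.
At step $t$ it reads the run up to $O_t'$, its own private memory and a private observation of $h$ with design $U_t$, and it returns a substitute for $Y_t$.
Using the substitutes throughout changes the joint law of $h$ and the run by at most $Cb\sqrt{\log n}$ in total variation, where $C$ is universal.
\end{proposition}

The device depends on the law of the run but has no other access to $h$.
It stores information and hands it out with slightly distorted designs, chosen so that the store is never overdrawn.
The proof is given in Appendix~\ref{APP:EXCH}.

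\section{Discussion}

We have shown that sequentially interactive local privacy is asymptotically a problem of optimal design in Gaussian white noise.
In the proof, a private answer acts as a linear Gaussian observation whose information is the Fisher information operator of the channel at a running estimate of $f$.
This operator has trace at most $a^2$, as in \cite{BCO}.
The $k$-th singular value of the design is therefore at most $a/\sqrt k$, which is the least degree of ill-posedness $1/2$ suggested in \cite{BDKS}.

The same trace bound explains why the smoothness threshold disappears.
Classical Gaussian approximation works when the number of estimable parameters is small compared with $\sqrt n$, and this is the meaning of $s>1/2$.
Under privacy, that number is of order $n^{1/(2s+2)}$, which is small compared with $\sqrt n$ for every $s>0$.

Some questions remain open.
Our kernels are obtained from a minimax argument and are not computationally efficient.
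Localisation is required in $\L^2$, which leaves out $s\leq d(1/p-1/2)$ when $p<2$.
Finally, we have not treated fully interactive protocols, in which a data holder may be questioned repeatedly.

\appendix

\section{Proofs of Section~\ref{SEC:WN}}\label{APP:WN}

In Appendices~\ref{APP:WN} and~\ref{APP:LIN} we assume that $b\log^3n$ is smaller than a suitable universal constant, since the theorems are trivial otherwise.
All spaces of observations are standard Borel, and all constructions are measurable functions of the past.

\subsection{The local setting}\label{SS:LOCAL}

Let $f$ be drawn from a prior $\pi$ on finitely many densities that lie within distance $\rho$ of some $f_0\in\L^2(\nu)$.
Let $H$ be the span of the differences $f-f_0$, and put $h=a(f-f_0)$.
Fix a protocol with at most $n$ steps, called the \emph{target}, in $\Pc$, in $\Gc$, or in $\Lc_\sigma$ with $\sigma\leq a$.

Let $\fhat_t$ be the posterior mean of $f$ given the seed and the first $t-1$ answers.
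We fix a version with values in the convex hull of the support of $\pi$, so that $\fhat_t$ is a density.
Put $u_t=a(f-\fhat_t)$.
Then $|h|\leq b$ and $|u_t|\leq2b$.
Since $h-u_t$ is known at step $t$, observing $u_t$ with some design is the same as observing $h$.

In $\Pc$ and $\Gc$, let $K_t$ be the $t$-th query and let $P_t$ be the law with density $K_t\fhat_t$.
Let $\psi_t(z)$ be the orthogonal projection on $H$ of $a^{-1}\{q_t(z\mid\cdot)/K_t\fhat_t(z)-1\}$.
Privacy gives $|\psi_t|\leq1$.
Moreover $\int\psi_t\,\dd P_t=0$ and
\[ X_t(z):=\ip{\psi_t(z)}{u_t}=\frac{K_tf(z)}{K_t\fhat_t(z)}-1. \]
So a private answer has density $1+X_t$ with respect to $P_t$.
After subtraction of $2(K_t\fhat_t)^{1/2}$, a white noise answer is an observation of $G(X_t)\in\L^2(P_t)$, where
\[ G(x)=2(\sqrt{1+x}-1),\qquad |G(x)-x|\leq x^2. \]
In $\Lc_\sigma$, let $\psi_t$ be the projection of $\sigma\varphi_t/a$, let $P_t$ be a point mass, and put $X_t=\ip{\psi_t}{u_t}$.
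In all cases we put
\[ x_t=\int X_t^4\,\dd P_t. \]
The next two lemmas are proved in Section~\ref{SS:AUX}.

\begin{lemma}\label{LEM:PRED}
For a universal constant $C$, we have $\E\sum_tx_t\leq\eta:=Cb^2\log^2n$.
Consequently $\E\sum_t\int X_t^2\,\dd P_t\leq\sqrt{n\eta}$.
\end{lemma}

For the second lemma, fix a step and drop the index $t$.
Put $N=n^3$, $\gamma^{-2}=C_1\log n$ with a large constant $C_1$, and $J=\lceil96\gamma^{-2}\log n\rceil$.
We define an \emph{adaptive experiment} $\Ac$ with parameter $u\in H$.
Draw $Z_1,\ldots,Z_N$ independently from $P$, write $\psi_i=\psi(Z_i)$, and start from the weights $w_i=1/N$.
In round $j=1,\ldots,J$, put $\bar\psi=\sum_iw_i\psi_i$ and observe $u$ with the design
\[ V_ju=\big(\gamma w_i\ip{\psi_i-\bar\psi}{u}\big)_{i\leq N}. \]
Call the result $y_j\in\R^N$.
If $\max_i|y_{ji}|\leq1/(2\gamma)$, update the weights by
\[ w_i\leftarrow w_i\big(1+\gamma(y_{ji}-\ip{w}{y_j})\big). \]
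They remain a probability vector.
Otherwise the round \emph{fails}: the weights are frozen and all later designs are zero.
At the end, draw an index $I$ according to $w$ and output $Z=Z_I$.

Let $\omega$ be the complete record of $\Ac$, and let $\P_0$ be its law for $u=0$.
Let $L_j(u)$ be the likelihood ratio of the record up to round $j$.
Let $\Omega_j$ be the event that no round before round $j$ fails, and put $S=\sum_jV_j^*y_j$ and $X=\ip{\psi(Z)}u$.

\begin{lemma}\label{LEM:EMB}
We have $\|V_j\|_\HS^2\leq1/2$, and $Z$ has law $P$ under $\P_0$.
Let $|u|\leq2b$ and $x=\E_0X^4$.
Then $1/2\leq L_{j-1}(u)\leq2$ on $\Omega_j$, and
\begin{align}
\E_0(L_J(u)-1-X)^2+\E_0(G(X)-\ip Su)^2&\lesssim x+n^{-3},\label{EQ:EMB1}\\
\E_0[(L_{j-1}(u)-1)^4\1_{\Omega_j}]+\E_0|V_ju|^4&\lesssim x+n^{-3}.\label{EQ:EMB2}
\end{align}
\end{lemma}

The \emph{averaged experiment} $\Bc$ consists of $J$ independent observations of $u$.
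The $j$-th has the design $\mathbf V_j\colon H\to\L^2(\P_0;\R^N)$ given by $(\mathbf V_ju)(\omega)=V_j(\omega)u$, whose information is $\E_0V_j^*V_j$.
The total information is $\E_0SS^*$.
Hence $\Bc$ is equivalent to an observation of $\ip Su\in\L^2(\P_0)$.

Inequality \eqref{EQ:EMB1} now provides four \emph{conversions} that do not depend on $u$.
\begin{itemize}
\item The output of $\Ac$ can replace a private answer.
Conversely, from a private answer $Z$ we can draw $\omega\sim\P_0(\cdot\mid Z)$.
This record has density $1+X\geq1/2$ with respect to $\P_0$, whereas the record of $\Ac$ has density $L_J(u)$.
\item A white noise answer can replace $\Bc$, and conversely.
Indeed, they are equivalent to observations of $G(X)$ and of $\ip Su$ in the same space $\L^2(\P_0)$.
\end{itemize}
Each conversion has a KL error $\lesssim x+n^{-3}$.
For the first two, we bound the KL divergence of $L_J(u)\P_0$ from $(1+X)\P_0$ by the $\chi^2$-divergence.

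\subsection{Proof of Theorem~\ref{THM:MAIN}}

We first treat the local setting.

\begin{proposition}\label{PROP:LOCAL}
A target in $\Pc$ can be simulated in $\Gc$, and a target in $\Gc$ can be simulated in $\Pc$, with the same number of steps and with a total variation error whose $\pi$-average is $\lesssim b\log^3n$.
\end{proposition}

\begin{proof}
A \emph{system} is a rule that, given $f\sim\pi$, draws the seed of the target and produces the answers one by one, possibly along with further observations.
In every system, $K_t$, $\fhat_t$, $\psi_t$ and $x_t$ are given by the same functions as in the target.
The \emph{history} consists of everything drawn so far except $f$.

Every system is supplied with a \emph{referee} who knows $f$.
Before step $t$, the referee announces whether $x_1+\dots+x_t>\theta:=b/\log n$.
If so, the system stops: nothing more is observed and all later designs are zero.
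The announcements are part of the history.
Let $\Xi\leq\theta$ be the sum of the $x_t$ over the steps that are carried out.

We shall construct a chain of $2J+3$ systems, the first of which is the target.
We compare them through the joint law of $f$, the seed and the answers up to the stopping time.
Let $D$ be the largest total variation distance between the first system and another member of the chain.
By Lemma~\ref{LEM:PRED}, $\E\,\Xi\leq\eta+\theta D$ in every member.
We shall check that consecutive members are at distance
\begin{equation}\label{EQ:LINK}
\lesssim(\eta+\theta D)^{1/2}.
\end{equation}
By Pinsker's inequality and the chain rule, \eqref{EQ:LINK} holds when the KL divergence in one of the two orders is $\lesssim\E\,\Xi+n^{-2}$.
This covers the use of one of the four conversions at every step.
The error in Proposition~\ref{PROP:EXCH} also satisfies \eqref{EQ:LINK}.

\smallskip
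\noindent\emph{1. Case: the target is in $\Pc$.}
The first link replaces each private answer by the output of $\Ac$ with parameter $u_t$.
Then we treat the rounds in the order $j=J,\ldots,1$.
When round $j$ is treated, rounds $1,\ldots,j$ of every step are still genuine, and the later rounds are produced by devices.
We use two links.

(i) At step $t$, write $\omega_{<j}$ for $Z_1,\ldots,Z_N$ and the rounds before round $j$.
Let $r_t(\omega_{<j})$ be the average of $L_{j-1}(u_t)$ over the posterior law of $f$, given the history up to the announcement for step $t$.
Replace the design $V_j$ by $r_t^{-1/2}V_j$.
The posterior is that of the modified system, so $r_t$ is defined by recursion in $t$.
Given that history, $r_t$ is the density of $\omega_{<j}$ with respect to $\P_0$.

The design vanishes outside $\Omega_j$, and on $\Omega_j$ both $r_t$ and $L_{j-1}(u_t)$ lie in $[1/2,2]$.
Thus the KL divergence of the modified system from the previous one is at most a constant times
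\begin{equation}\label{EQ:REWEIGHT}
\E\sum_t\E_0\big[(r_t-1)^2|V_ju_t|^2\big]
\leq\E\sum_t\E_0\big[(r_t-1)^4\1_{\Omega_j}+|V_ju_t|^4\big]\lesssim\E\,\Xi+n^{-2}.
\end{equation}
The sums run over the steps that are carried out.
The last bound follows from \eqref{EQ:EMB2} and Jensen's inequality for the posterior average.

(ii) Apply Proposition~\ref{PROP:EXCH}, with $Y_t$ the modified round $j$ of step $t$ and $O_t'=\omega_{<j}$.
The variable $O_t$ collects everything after $Y_{t-1}$ up to the announcement for step $t$, including the inputs and memories of the devices already installed.
Given the run up to $O_t$, the expected information of $Y_t$ is
\[ \E_0[r_t\cdot r_t^{-1}V_j^*V_j]=\mathbf V_j^*\mathbf V_j. \]
We may therefore take $U_t=\mathbf V_j$.
Round $j$ is now produced by a device that reads the $j$-th component of $\Bc$.

After round $1$ has been treated, $f$ enters only through the referee and one copy of $\Bc$ per step.
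The last link produces this copy from the white noise answer to $K_t$.

\smallskip
\noindent\emph{2. Case: the target is in $\Gc$.}
The first link produces each white noise answer from $\Bc$.
Then we treat the components of $\Bc$ in the order $j=1,\ldots,J$.
When component $j$ is treated, every step contains the part $\omega_{<j}$ of a genuine experiment $\Ac$ with parameter $u_t$.
(For $j=1$, we draw $Z_1,\ldots,Z_N$ and do not use them yet.)
The components before $j$ are produced by devices from $\omega_{<j}$ and the history, and the remaining components are genuine.

(i) Define $r_t$ as in the first case, and replace the design $\mathbf V_j$ by $\sqrt{r_t}\,\mathbf V_j$, where $\sqrt{r_t}$ acts by multiplication on $\L^2(\P_0;\R^N)$.
The KL divergence is $\frac12\E\sum_t\E_0[(\sqrt{r_t}-1)^2|V_ju_t|^2]$, and \eqref{EQ:REWEIGHT} applies again.

(ii) Apply Proposition~\ref{PROP:EXCH}, with $Y_t$ the modified component $j$.
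Here $O_t'$ consists of $\omega_{<j}$ and the work of the earlier devices at step $t$, and $O_t$ is as before.
Take $U_t=V_j(\omega_{<j})$.
The conditional expectation of $U_t^*U_t$ is $\E_0[r_tV_j^*V_j]$, which is the information of $Y_t$.
The private input of the new device is a genuine round $j$ of $\Ac$.

After component $J$ has been treated, $f$ enters only through the referee and one record of $\Ac$ per step.
This record does not depend on the outputs of the devices in the same step, so it can be drawn at the start of the step.
The last link produces it from the private answer to $K_t$.

\smallskip
\noindent\emph{Conclusion.}
In both cases, \eqref{EQ:LINK} gives $D\lesssim J(\eta+\theta D)^{1/2}$.
Since $J\lesssim\log^2n$, it follows that
\[ D\lesssim J\sqrt\eta+J^2\theta\lesssim b\log^3n. \]
The referee stops the first system with probability at most $\eta/\theta\lesssim b\log^3n$, and the last one with probability at most $\eta/\theta+D$.
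Remove the referee from both systems, and let the devices act as if every announcement were to continue.
The first system becomes the target.
The last becomes a protocol in the other model, followed by a Markov kernel.
Their distance is at most $2D+2\eta/\theta$.
\end{proof}

Theorem~\ref{THM:MAIN} follows from Proposition~\ref{PROP:LOCAL} and the next lemma.

\begin{lemma}\label{LEM:GLOBAL}
Let $\Mc$ and $\Mc'$ be among $\Pc$, $\Gc$ and $\Lc_\sigma$ with $\sigma\leq a$.
Suppose that, for every prior as in Section~\ref{SS:LOCAL}, every target in $\Mc'$ can be simulated in $\Mc$ with the same number of steps and average error at most $e$.
If $\Fc$ is totally bounded and $(m,\rho,\beta)$-localisable in $\Mc$, then
\[ \delta_n(\Mc,\Mc')\lesssim e':=e+\beta+\frac1n+\Big(\frac{m\,b\log n}{\sqrt n}\Big)^{1/2}. \]
\end{lemma}

\begin{proof}
Fix a target with $n$ steps and a prior $\pi$.
Choose $m$ steps uniformly at random, and generate their answers from $\fhat_t$ in place of $f$.
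Such a step has a KL cost $\lesssim\int X_t^2\,\dd P_t$.
By Lemma~\ref{LEM:PRED}, the total cost is $\lesssim(m/n)\sqrt{n\eta}\lesssim mb\log n/\sqrt n$.
The result is a protocol with $n-m$ steps, to which the hypothesis applies.
So the original target can be simulated in $n-m$ steps with average error $\lesssim e'$.

Simulators can be mixed by means of the seed, and total variation is convex.
By the minimax theorem, for each finite set $\Fc_1\subset\Fc$ contained in a ball of radius $\rho$, there is one simulator with $n-m$ steps whose error is $\lesssim e'$ at every $f\in\Fc_1$.

Let $\Fc_0\subset\Fc$ be a finite net of $\Fc$ with mesh $a^{-1}n^{-3/2}$.
Run the pilot protocol, and then the simulator for $\Fc_1=\{f\in\Fc_0:\|f-\fhat_0\|\leq\rho\}$.
This takes $n$ steps and has error $\lesssim e'$ at every $f\in\Fc_0$.
In all three models, the KL divergence between the answers under $f$ and $g$ is $\lesssim a^2\|f-g\|^2$.
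Hence $\TV(P_f^\Pi,P_g^\Pi)\lesssim a\sqrt n\,\|f-g\|$ for every protocol, and the bound extends to $\Fc$.
\end{proof}

\subsection{Proof of Corollary~\ref{COR:BESOV}}\label{SS:BESOV}

By the Besov embedding, $\Fc$ is bounded in $\Bc^{s'}_{2\infty}$ for some $s'\in(0,1)$.
Thus each $f\in\Fc$ is within $O(k^{-s'})$ of its histogram on $M=k^d$ equal cubes, and $\Fc$ is totally bounded.
If $\alpha\leq n^{-1/5}$, take $m=\beta=0$ and a constant $\rho$.

Otherwise take $m=\lfloor\sqrt n\rfloor$ and $M\asymp n^{1/40}$.
For each cube, use $\lfloor m/M\rfloor$ randomised response queries, with $\varphi$ the indicator of the cube.
They estimate the mass of the cube with mean squared error $O(M/(m\tau^2))$.
In $\Pc$ we average the answers.
In $\Gc$ each answer yields a normal variable with variance one and mean $(2+2\tau\int\varphi f)^{1/2}$; we average these, truncate to $[0,2]$ and invert.
The resulting histogram satisfies
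\[ \E\|\fhat_0-f\|^2=O\big(M^3/(m\tau^2)+k^{-2s'}\big)=O(n^{-4c'}) \]
for some $c'>0$.
By Markov's inequality we may take $\rho=n^{-c'}$ and $\beta=O(n^{-2c'})$.
In both cases $\varepsilon_n=O(n^{-c})$ for $\alpha\leq c\log n$, provided that $c$ is small enough.
\qed

\subsection{Proofs of the auxiliary results}\label{SS:AUX}

\begin{proof}[Proof of Lemma~\ref{LEM:PRED}]
Let $g=G$ in $\Gc$, and let $g$ be the identity in the other models.
It is bi-Lipschitz on $[-1/2,1/2]$, and we extend it from there to $\R$ with Lipschitz constant $2$.
Write $\E_t$ for the expectation given the seed and the first $t-1$ answers, and put
\[ W_t(z)=g(X_t(z))-\E_tg(X_t(z)). \]
Then $|W_t|\leq8b\leq1$.
Since $\E_tX_t(z)=0$, comparison with a conditionally independent copy gives $\E_tX_t(z)^4\lesssim\E_tW_t(z)^4$.

Let $\epsilon>0$ and $R=h+\epsilon\xi$, where $\xi$ is standard normal in $H$ and independent of everything else.
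Put $\overline W_t=\E_t[W_t\mid R]$.
We claim that the conditional mutual information between $R$ and the $t$-th answer, given the past, is $\gtrsim\E\int\overline W_t^2\,\dd P_t$.
In $\Pc$, the predictive laws with and without $R$ have the densities $1+\overline W_t$ and $1$ with respect to $P_t$, which proves the claim.
In $\Gc$ and $\Lc_\sigma$, the predictive law without $R$ is a mixture of standard Gaussian laws whose means lie in a ball of radius one.
By Hoeffding's lemma it is subgaussian with variance factor $2$ in each direction.
Conditioning on $R$ shifts its mean by a vector of squared norm $\int\overline W_t^2\,\dd P_t$.
By the Donsker--Varadhan formula, the KL divergence is at least a quarter of this quantity.

By the chain rule and data processing, these mutual informations add up to at most $I(R;h)\leq b^2/(2\epsilon^2)$.
Therefore
\begin{equation}\label{EQ:INFO}
\E\sum_t\int\overline W_t^2\,\dd P_t\lesssim b^2/\epsilon^2.
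\end{equation}

The variable $X_t(z)+\epsilon\ip{\psi_t(z)}\xi$ is a function of $z$, $R$ and the past.
Also, $\ip{\psi_t(z)}\xi$ is conditionally normal with variance at most one.
Hence, for $z\sim P_t$ and $p=2\log n$, the $\L^p$-norm of $W_t-\overline W_t$ is at most $4\epsilon\sqrt p$.
Given $r\in(0,1]$, choose $\epsilon=r/(8e\sqrt p)$.
Then $|W_t-\overline W_t|\leq r/2$ except with probability $e^{-p}=n^{-2}$.
When this holds and $|W_t|>r$, we have $W_t^2\leq4\overline W_t^2$.
So \eqref{EQ:INFO} yields
\[ T(r):=\E\sum_t\int W_t^2\1_{\{|W_t|>r\}}\,\dd P_t\lesssim\frac{b^2\log n}{r^2}. \]
We also have $T(r)\leq64nb^2$.
Using the latter bound for $r\leq n^{-1/2}$, we obtain
\[ \E\sum_t\int W_t^4\,\dd P_t=\int_0^12rT(r)\,\dd r\lesssim b^2\log^2n. \]
The second assertion follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{LEM:EMB}]
We have $\|V_j\|_\HS^2\leq4\gamma^2\leq1/2$.
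Under $\P_0$, the $y_j$ are pure noise.
Hence the weights and $I$ are independent of $Z_1,\ldots,Z_N$, and $Z$ has law $P$.
A failure occurs with probability at most $2JN\exp(-1/(8\gamma^2))\leq n^{-6}$ if $C_1$ is large.

Next we show that the weights concentrate.
In a successful round, $w_i$ and $w_k$ are multiplied by numbers $v,v'\in[0,2]$ with $v-v'=\gamma(y_{ji}-y_{jk})$, and
\[ \sqrt{vv'}\leq\frac{v+v'}2-\frac{(v-v')^2}{16}. \]
The event of success is symmetric in $y_j$ and has probability close to one.
So for $i\neq k$, the conditional expectation of $\sqrt{vv'}$ on this event is at most $1-\gamma^2/16$.
Write $\Omega=\Omega_{J+1}$, and let $\bar\psi_j$ be the weighted mean after round $j$.
With the final weights $w$,
\[ \E_0[|\psi_I-\bar\psi_J|^2\1_\Omega]\leq2\,\E_0\Big[\1_\Omega\sum_{i\neq k}\sqrt{w_iw_k}\Big]\leq2N(1-\gamma^2/16)^J\leq2n^{-3}. \]
Moreover $\E_0|\bar\psi_0|^2\leq1/N=n^{-3}$, since $\psi$ is centred.

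Put $A_j=\sum_{k\leq j}\ip{V_k^*y_k}u$ and $Q_j=\sum_{k\leq j}|V_ku|^2$, and write $A=A_J$ and $Q=Q_J$.
Then $L_j(u)=\exp(A_j-Q_j/2)$, and $Q\leq16\gamma^2Jb^2$ is small.
In a successful round, the update rule gives $\bar\psi_j-\bar\psi_{j-1}=V_j^*y_j$.
So on $\Omega_j$ we have $|A_{j-1}|\leq4b$, and hence $L_{j-1}(u)\in[1/2,2]$.

On $\Omega$ we have $A-X=\ip{\bar\psi_J-\psi_I-\bar\psi_0}u$, which is bounded by one.
Since $Q\leq1$, we have $\E_0e^{\lambda A}\leq e^{\lambda^2/2}$ for all real $\lambda$.
By the Cauchy--Schwarz inequality, the complement of $\Omega$ thus contributes $O(n^{-3})$ to any fixed moment of $A$, $X$ or $L_J(u)$.
It follows that
\[ \E_0(A-X)^2+\E_0(A-X)^4\lesssim n^{-3}. \]
Under $\P_0$, $(A_j)$ is a martingale with predictable quadratic variation $(Q_j)$.
Jensen's inequality and Burkholder's inequality $\E_0Q^2\lesssim\E_0A^4$ \cite{Bur} give
\[ \max_j\E_0A_j^4+\E_0Q^2\lesssim\E_0A^4\lesssim x+n^{-3}. \]
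Now \eqref{EQ:EMB1} follows from $|G(X)-X|\leq X^2$ and from $|L_J(u)-1-A|\lesssim A^2+Q$ on $\Omega$.
Inequality \eqref{EQ:EMB2} follows from $|V_ju|^2\leq Q$ and from $|L_{j-1}(u)-1|\lesssim|A_{j-1}|+Q$ on $\Omega_j$.
\end{proof}

\section{Proofs of Section~\ref{SEC:LIN}}\label{APP:LIN}

\subsection{Proof of Theorem~\ref{THM:LIN}}

By Theorem~\ref{THM:MAIN}, Lemma~\ref{LEM:GLOBAL} and the triangle inequality, it suffices to give three simulations in the local setting.

\smallskip
\noindent\emph{A target in $\Gc$, simulated in $\Lc_{a/2}$.}
Replace the mean $G(X_t)$ by $X_t$.
By Lemma~\ref{LEM:PRED}, the KL cost is at most $\eta/2$.
The answers are now observations with the designs $V_tu=\ip{\psi_t(\cdot)}u\in\L^2(P_t)$.
Draw $O_t'=Z'\sim P_t$ and put $U_tu=\ip{\psi_t(Z')}u$.
Proposition~\ref{PROP:EXCH} applies.

The function $q_t(Z'\mid\cdot)/K_t\fhat_t(Z')$ has infimum at most one, so its oscillation is at most $a$.
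It therefore equals a constant plus $(a/2)\varphi$ with $|\varphi|\leq1$, and $U_tu_t=(a/2)\int\varphi\,(f-\fhat_t)\,\dd\nu$.
Up to a known shift, the input of the device is thus an answer in $\Lc_{a/2}$.
The total error is $\lesssim b\log n$.

\smallskip
\noindent\emph{A target in $\Lc_\tau$, simulated in $\Gc$.}
Here $X_t=\tau\int\varphi_t(f-\fhat_t)\,\dd\nu$.
Put $p_\pm=(1\pm\tau\int\varphi_t\fhat_t\,\dd\nu)/2$, so that $p_\pm\geq1/4$.
The white noise answer to randomised response to $\varphi_t$ yields independent normal variables $y_\pm$ with variance one and means $\sqrt{p_\pm}\,G(\pm X_t/(2p_\pm))$.
The variable
\[ 2\sqrt{p_+p_-}\,\big(\sqrt{p_-}\,y_+-\sqrt{p_+}\,y_-\big) \]
has mean $X_t+O(X_t^2)$ and variance $4p_+p_-\leq1$.
Add independent noise to raise the variance to one, and add the known constant $\tau\int\varphi_t\fhat_t\,\dd\nu$.
This reproduces the answer in $\Lc_\tau$ with a KL error $\lesssim x_t$.
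By Lemma~\ref{LEM:PRED}, the total variation error is $\lesssim b\log n$.

\smallskip
\noindent\emph{A target in $\Lc_{a/2}$, simulated in $\Lc_\tau$.}
Put the same query in $\Lc_\tau$, and add $(a/2-\tau)\int\varphi_t\fhat_t\,\dd\nu$ to the answer.
The error in the mean is $(1-2\tau/a)X_t$, and $0\leq1-2\tau/a\leq\alpha$.
By Lemma~\ref{LEM:PRED}, the KL cost is $\lesssim\alpha^2\sqrt n\,b\log n$.
\qed

\subsection{Proof of Corollary~\ref{COR:LIN}}

The pilot estimator of Section~\ref{SS:BESOV} works in the linear models as well, so that $\varepsilon_n=O(n^{-c})$.
For the first statement, Theorem~\ref{THM:LIN} shows that $\Lc_{a/2}$ simulates all $\alpha$-private protocols.
Applied at the level $\alpha'\leq1$, with $\Kc$ the set of randomised response channels, it shows that these channels simulate $\Lc_{a/2}$.

For the second statement, note that $b=O(\alpha+1/n)$ if $\alpha\leq n^{-1/5}$, and $b=O(\alpha n^{-c'}+1/n)$ otherwise.
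In both cases $\alpha^2\sqrt n\,b\log n$ is polynomially small when $\alpha\leq n^{-1/6}$.
\qed

\section{Proof of Proposition~\ref{PROP:EXCH}}\label{APP:EXCH}

The device is constructed in Section~\ref{SS:DEVICE}.
It rests on the following lemma, which is proved in Section~\ref{SS:CONTROL} by means of a matrix inequality from Section~\ref{SS:MATRIX}.

\begin{lemma}\label{LEM:CONTROL}
Let $(\mathcal H_t)_{0\leq t\leq n}$ be a filtration, and let $h$ be a random vector in a Euclidean space $H$ with $|h|\leq1$.
Let $S_t,D_t\succeq0$ be adapted matrices with trace at most one.
Suppose that, for each $t$, one of them is the conditional expectation of the other given $\mathcal H_{t-1}$.
Then there are adapted square matrices $\widetilde V_t$ such that
\[ B_t:=\sum_{k\leq t}(S_k-\widetilde V_k^*\widetilde V_k)\succeq0 \]
for all $t$ and all outcomes, and
\[ \E\sum_t|(\widetilde V_t-D_t^{1/2})h|^2\lesssim\log n. \]
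\end{lemma}

\subsection{Construction of the device}\label{SS:DEVICE}

Apply Lemma~\ref{LEM:CONTROL} to $h/b$ with $2n$ steps.
At the time of $O_t$ both matrices are zero.
At the time of $O_t'$ they are $S_t=U_t^*U_t$ and $D_t=V_t^*V_t$.
At the former times we may take $\widetilde V=0$, which only increases $B$ and decreases the cost.
We obtain matrices $\widetilde V_t$ and $B_t$ that are functions of the run up to $O'_t$, with $B_t\succeq0$ and $B_{t-1}+S_t=\widetilde V_t^*\widetilde V_t+B_t$.

The memory of the device is a vector $M_t$ whose law, given $h$ and the run up to $Y_t$, is $\mathcal N(B_th,B_t)$.
We start with $M_0=0$.
Given $h$ and the run up to $Y_{t-1}$, the variables $O_t$ and $O_t'$ are independent of $M_{t-1}$.
On reading its input $y$, the device can therefore form
\[ T=M_{t-1}+U_t^*y\sim\mathcal N\big((B_{t-1}+S_t)h,\,B_{t-1}+S_t\big). \]
Consider independent vectors $\widetilde Y\sim\mathcal N(\widetilde V_th,I)$ and $M_t\sim\mathcal N(B_th,B_t)$.
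The statistic $\widetilde V_t^*\widetilde Y+M_t$ is sufficient for $h$ and has the same law as $T$.
The device draws $(\widetilde Y,M_t)$ from the conditional law given that this statistic equals $T$, a law that does not involve $h$.
It stores $M_t$.
To $\widetilde Y$ it applies the kernel that turns an observation with design $D_t^{1/2}$ into one with design $V_t$, and it returns the result.

The required property of the memory is preserved.
By the chain rule, the KL divergence of the original run from the new one is at most
$\frac12\E\sum_t|(\widetilde V_t-D_t^{1/2})h|^2\lesssim b^2\log n$.
Pinsker's inequality completes the proof.
\qed

\subsection{A matrix inequality}\label{SS:MATRIX}

For a matrix $A\succeq0$, write $\widehat A=A+I/n$ and $\ell(A)=\log(I+nA)$.
For $N,C,\Gamma\succeq0$, define
\[ \Phi(N,C)=\tr\big[\widehat C\,(\ell(N)-2\ell(C))\big],\qquad
\sigma_\Gamma(N,C)=\tr\big(\Gamma\widehat N\widehat C^{-1}\widehat N\big). \]
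The function $\sigma_\Gamma$ is jointly convex, because $(v,C)\mapsto v^*C^{-1}v$ is.
Up to an affine function,
\begin{equation}\label{EQ:PHI}
-\Phi(N,C)=\tr\widehat C(\log\widehat C-\log\widehat N)+\tr\widehat C\log\widehat C.
\end{equation}
The first term is the relative entropy, which is jointly convex on pairs of positive definite matrices by Lieb's theorem \cite{Lieb,Bha}.
Thus $\Phi$ is jointly concave.
It is increasing in $N$, since the logarithm is operator monotone.

If $\tr N,\tr C\leq4$, then $|\Phi(N,C)|\lesssim\log n$, whatever the dimension.
Indeed, for $A\in\{N,C\}$ we have $0\leq\tr C\ell(A)\leq4\log(1+4n)$ and $0\leq n^{-1}\tr\ell(A)\leq\tr A$.

\begin{lemma}\label{LEM:MATRIX}
Let $N_0,C_0,N_1,C_1,\Gamma\succeq0$ with $\tr\Gamma\leq1$.
Let $\mathfrak b\geq0$ be the amount by which the tangent plane of $\Phi$ at $(N_0,C_0)$ exceeds $\Phi$ at $(N_1,C_1)$.
Then
\[ |\tr(N_1-N_0)\Gamma|\leq\tfrac18\big\{\sigma_\Gamma(N_0,C_0)+\sigma_\Gamma(N_1,C_1)\big\}+8\mathfrak b. \]
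\end{lemma}

\begin{proof}
Put $\Delta=N_1-N_0$ and $E=C_1-C_0$.
Consider the point $(N,C)=(N_0,C_0)+v(\Delta,E)$ for $v\in[0,1]$.
Let $\mathfrak h(v)$ be the second derivative of $-\Phi$ along the segment at this point, so that $\mathfrak b=\int_0^1(1-v)\mathfrak h(v)\,\dd v$.

Let $\mathcal Q$ be the Hessian of the first term in \eqref{EQ:PHI} at $(N,C)$.
It is a non-negative quadratic form, and $\mathfrak h(v)=\mathcal Q(\Delta,E)+\mathcal Q(0,E)$.
Hence $\mathcal Q(\Delta,0)\leq2\mathfrak h(v)$.
Put $R=(\widehat N+sI)^{-1}$.
The formula $\log\widehat N=\int_0^\infty((1+s)^{-1}I-R)\,\dd s$ gives
\[ \int_0^\infty\|\widehat C^{1/2}R\Delta R^{1/2}\|_\HS^2\,\dd s=\tfrac12\mathcal Q(\Delta,0)\leq\mathfrak h(v). \]

The matrix $\widehat NR\,\Gamma\,\widehat NR$ equals $\Gamma$ at $s=0$ and tends to zero as $s\to\infty$.
Integrating its derivative, we obtain
\[ \tr\Delta\Gamma=2\int_0^\infty\tr\big(\Delta\widehat NR^2\Gamma\widehat NR\big)\,\dd s
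=2\int_0^\infty\tr\big[(\widehat C^{1/2}R\Delta R^{1/2})(\widehat NR^{3/2}\Gamma\widehat N\widehat C^{-1/2})\big]\,\dd s. \]
The second factor has squared Hilbert--Schmidt norm at most $\tr(\Gamma\widehat N^2R^3)\,\sigma_\Gamma(N,C)$, and $\int_0^\infty\widehat N^2R^3\,\dd s=I/2$.
By the Cauchy--Schwarz inequality and the convexity of $\sigma_\Gamma$,
\[ (\tr\Delta\Gamma)^2\leq2\mathfrak h(v)\,\sigma_\Gamma(N,C)\leq2\mathfrak h(v)\,\bar\sigma,\qquad
\bar\sigma:=\sigma_\Gamma(N_0,C_0)+\sigma_\Gamma(N_1,C_1). \]
Integration against $(1-v)\,\dd v$ yields $|\tr\Delta\Gamma|\leq2\sqrt{\mathfrak b\bar\sigma}\leq\bar\sigma/8+8\mathfrak b$.
\end{proof}

\subsection{Proof of Lemma~\ref{LEM:CONTROL}}\label{SS:CONTROL}

Put $C_t=\E[hh^*\mid\mathcal H_t]+I/\dim H$.
This is a martingale with $C_t\succeq I/\dim H$ and $\tr C_t\leq2$, and we fix a version with these properties everywhere.

For $\Lambda\succeq0$ and $C\succ0$, the parallel sum $\Lambda:C$ is defined by
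\[ v^*(\Lambda:C)v=\min_y\,\{y^*\Lambda y+(v-y)^*C(v-y)\}. \]
It is jointly concave, as a minimum of linear functions, and $0\preceq\Lambda:C\preceq C$.
Throughout, we write $N=\Lambda:(2C)$ and $M=NC^{-1}N$.
Then
\begin{equation}\label{EQ:PARALLEL}
\Lambda:C\preceq N-M/4,\qquad\Lambda\succeq N+M/4.
\end{equation}
Indeed, congruence by $C^{-1/2}$ reduces these inequalities to scalars $\lambda\geq0$ with $C=1$.
There $N=2\lambda/(\lambda+2)$ and $M/4=\lambda^2/(\lambda+2)^2$, whereas
\[ N-\frac\lambda{1+\lambda}=\frac{\lambda^2}{(\lambda+1)(\lambda+2)},\qquad\lambda-N=\frac{\lambda^2}{\lambda+2}. \]

For symmetric $B$ and $\tr C\leq2$, define the potential
\[ \Psi(B,C)=\sup_{\Lambda\succeq0}\,\{8\Phi(N,C)-\tr\Lambda B\}. \]
If $B\succeq0$, then $|\Psi(B,C)|\lesssim\log n$.
Otherwise $\Psi(B,C)=\infty$.

Given $B_{t-1}\succeq0$, let $\widetilde V_t$ be the minimiser over square matrices $V$ of
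\[ c_t(V)+\Psi(B_{t-1}+S_t-V^*V,C_t),\qquad c_t(V)=\tr(V-D_t^{1/2})C_t(V-D_t^{1/2})^*. \]
This function is strictly convex, lower semicontinuous, coercive and finite at $V=0$.
So the minimiser exists, is unique and measurable, and satisfies $B_t\succeq0$.
We claim that
\begin{equation}\label{EQ:STEP}
\E\big[c_t(\widetilde V_t)+\Psi(B_t,C_t)\mid\mathcal H_{t-1}\big]\leq\Psi(B_{t-1},C_{t-1})+\frac1{2n}.
\end{equation}
Since $\E|(\widetilde V_t-D_t^{1/2})h|^2\leq\E c_t(\widetilde V_t)$, summing \eqref{EQ:STEP} over $t$ proves the lemma.

To prove \eqref{EQ:STEP}, write $B=B_{t-1}$ and drop the index $t$.
The function
\[ c(V)+8\Phi(N,C)-\tr\Lambda(B+S-V^*V) \]
is continuous, convex in $V$ and concave in $\Lambda$.
Its minimisers in $V$ are $D^{1/2}C(C+\Lambda)^{-1}$, which stay in a compact ball as $\Lambda$ varies.
Sion's minimax theorem \cite{Sion} thus allows us to minimise over $V$ first.
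The minimum of $c(V)+\tr\Lambda V^*V$ is $\tr(\Lambda:C)D$.
With \eqref{EQ:PARALLEL}, we find that $c(\widetilde V)+\Psi(B_t,C)\leq\sup_\Lambda F(\Lambda)$, where
\[ F(\Lambda)=8\Phi(N,C)-\tr\Lambda B+\tr N(D-S)-\tfrac14\tr M(S+D). \]

Now let $\Lambda$ be bounded and $\mathcal H_t$-measurable.
Let $\E'$ and bars denote expectation given $\mathcal H_{t-1}$.
By assumption, $S$ and $D$ are, in some order, a matrix $\Gamma$ and its mean $\overline\Gamma$.
Therefore
\[ \E'\tr N(D-S)=\pm\,\E'\tr(N-\overline N)\Gamma. \]
Apply Lemma~\ref{LEM:MATRIX} to the pairs $(\overline N,\overline C)$ and $(N,C)$.
The linear part of the tangent plane has mean zero, so $\E'\mathfrak b=\Phi(\overline N,\overline C)-\E'\Phi(N,C)$.
By Jensen's inequality,
\[ \E'\sigma_\Gamma(\overline N,\overline C)=\sigma_{\overline\Gamma}(\overline N,\overline C)\leq\E'\sigma_{\overline\Gamma}(N,C). \]
Moreover $\widehat N\widehat C^{-1}\widehat N\preceq2M+2I/n$.
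Hence
\[ \E'\tr N(D-S)\leq\tfrac14\E'\tr M(S+D)+\frac1{2n}+8\Phi(\overline N,\overline C)-8\E'\Phi(N,C). \]
Inserting this in the definition of $F$ gives
\[ \E'F(\Lambda)\leq8\Phi(\overline N,\overline C)-\tr\overline\Lambda B+\frac1{2n}\leq\Psi(B,\overline C)+\frac1{2n}. \]
In the last step we used that $\overline N\preceq\overline\Lambda:(2\overline C)$ and that $\Phi$ is increasing in $N$.

Finally, take a dense sequence $\Lambda_1=0,\Lambda_2,\ldots$ of non-negative matrices, and let $\Lambda$ maximise $F$ among the first $k$ of them.
Monotone convergence as $k\to\infty$ bounds $\E'\sup_\Lambda F(\Lambda)$ by the same quantity.
Since $\overline C=C_{t-1}$, this is \eqref{EQ:STEP}.
\qed

\begin{thebibliography}{KLNRS11}

\bibitem[Adu25]{Adu} K. Adusumilli. Risk and optimal policies in bandit experiments. \emph{Econometrica} 93 (2025).

\bibitem[BC\"O20]{BCO} L. P. Barnes, W.-N. Chen and A. \"Ozg\"ur. Fisher information under local differential privacy. \emph{IEEE J. Sel. Areas Inf. Theory} 1 (2020).

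\bibitem[BS15]{BS} R. Bassily and A. Smith. Local, private, efficient protocols for succinct histograms. \emph{Proc. STOC} (2015).

\bibitem[BB20]{BB} T. Berrett and C. Butucea. Locally private non-asymptotic testing of discrete distributions is faster using interactive mechanisms. \emph{Proc. NeurIPS} (2020).

\bibitem[Bha07]{Bha} R. Bhatia. \emph{Positive Definite Matrices}. Princeton University Press, 2007.

\bibitem[BZ98]{BZ} L. D. Brown and C.-H. Zhang. Asymptotic nonequivalence of nonparametric experiments when the smoothness index is $1/2$. \emph{Ann. Statist.} 26 (1998).

\bibitem[Bur73]{Bur} D. L. Burkholder. Distribution function inequalities for martingales. \emph{Ann. Probab.} 1 (1973).

\bibitem[BDKS20]{BDKS} C. Butucea, A. Dubois, M. Kroll and A. Saumard. Local differential privacy: Elbow effect in optimal density estimation and adaptation over Besov ellipsoids. \emph{Bernoulli} 26 (2020).

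\bibitem[BRS23]{BRS} C. Butucea, A. Rohde and L. Steinberger. Interactive versus noninteractive locally differentially private estimation: Two elbows for the quadratic functional. \emph{Ann. Statist.} 51 (2023).

\bibitem[CCV25]{CCV} T. T. Cai, A. Chakraborty and L. Vuursteen. The cost of adaptation under differential privacy: Optimal adaptive federated density estimation. arXiv:2512.14337.

\bibitem[DJW18]{DJW} J. C. Duchi, M. I. Jordan and M. J. Wainwright. Minimax optimal procedures for locally private estimation. \emph{J. Amer. Statist. Assoc.} 113 (2018).

\bibitem[EM22]{EM} A. El Alaoui and A. Montanari. An information-theoretic view of stochastic localization. \emph{IEEE Trans. Inform. Theory} 68 (2022).

\bibitem[Eld16]{Eld} R. Eldan. Skorokhod embeddings via stochastic flows on the space of Gaussian measures. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 52 (2016).

\bibitem[HP23]{HP} K. Hirano and J. R. Porter. Asymptotic representations for sequential decisions, adaptive experiments, and batched bandits. arXiv:2302.03117.

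\bibitem[IR26]{IR} Y. Issartel and F. Roueff. On the privacy cost for dependent Gaussian data: spectral density estimation under local differential privacy. arXiv:2608.24847.

\bibitem[KLNRS11]{KLNRS} S. P. Kasiviswanathan, H. K. Lee, K. Nissim, S. Raskhodnikova and A. Smith. What can we learn privately? \emph{SIAM J. Comput.} 40 (2011).

\bibitem[KR26]{KR} A. Khan and T. Randrianarisoa. Adaptive confidence sets for nonparametric density estimation under local differential privacy. arXiv:2610.15982.

\bibitem[Lie73]{Lieb} E. H. Lieb. Convex trace functions and the Wigner--Yanase--Dyson conjecture. \emph{Adv. Math.} 11 (1973).

\bibitem[LCH26]{LCH} Y. Liu, X. Chang and Q. Hu. Sharp critical rates for locally private distribution estimation. arXiv:2611.01289.

\bibitem[Lue98]{Lue} G. S. Lueker. Average-case analysis of off-line and on-line knapsack problems. \emph{J. Algorithms} 29 (1998).

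\bibitem[Mei11]{Mei} A. Meister. Asymptotic equivalence of functional linear regression and a white noise inverse problem. \emph{Ann. Statist.} 39 (2011).

\bibitem[Nus96]{Nus} M. Nussbaum. Asymptotic equivalence of density estimation and Gaussian white noise. \emph{Ann. Statist.} 24 (1996).

\bibitem[RSH18]{RSH} K. Ray and J. Schmidt-Hieber. The Le Cam distance between density estimation, Poisson processes and Gaussian white noise. \emph{Math. Stat. Learn.} 1 (2018).

\bibitem[RS20]{RS} A. Rohde and L. Steinberger. Geometrizing rates of convergence under local differential privacy constraints. \emph{Ann. Statist.} 48 (2020).

\bibitem[Sio58]{Sion} M. Sion. On general minimax theorems. \emph{Pacific J. Math.} 8 (1958).

\bibitem[Ste24]{Ste} L. Steinberger. Efficiency in local differential privacy. \emph{Ann. Statist.} 52 (2024).

\bibitem[Vuu24]{Vuu} L. Vuursteen. Optimal private and communication constraint distributed goodness-of-fit testing for discrete distributions in the large sample regime. arXiv:2411.01275.

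\end{thebibliography}

\end{document}
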